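# Zero-cycles on rationally connected varieties in positive and mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be an algebraically closed field of characteristic $p>0$. We prove that $CH_0(X)=\mathbb Z$ for every smooth projective separably rationally connected variety $X$ over $k((t))$ or over the function field of a curve over $k$. The result includes $p$-primary torsion and assumes nothing about dimension, reduction or resolution of singularities. Over complete discretely valued fields of characteristic $0$ with residue field $k$, we prove the same in every bounded family once $p$ is large. For semistable reduction we prove it up to $p$-primary torsion for all $p$.

## 1. Introduction

An *SRC variety* is a smooth, projective, geometrically integral, separably rationally connected variety. In characteristic $0$, "separably" can be omitted. Let $A_0(X)$ be the kernel of $\deg\colon CH_0(X)\to\mathbb Z$. Colliot-Thélène asked whether $A_0(X)=0$ for SRC varieties over Laurent series fields, function fields of curves and similar fields [CT, Question 11.3].

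### Known results

- Geometrically rational surfaces were treated in [CT83] and [EW].
- Kollár [Kol04] settled the case of smooth SRC reduction, in any characteristic.
- Lange [Lan] treated geometrically retract rational varieties with strictly semistable reduction.
- Tian [Tia] proved that $CH_0(X)=\mathbb Z$ over $k((t))$, with $k$ algebraically closed of characteristic $0$, if $\dim X\le3$. In higher dimension he assumed the integral Hodge conjecture for one-cycles on rationally connected varieties, or the Tate conjecture for surfaces.
- That case of the integral Hodge conjecture was proved in the 2026 preprints [IHC] and [Wu]. This makes Tian's theorem unconditional [IHC, Corollary 1.4]. Function fields of complex curves are treated in [ASR, Lemma 27].
- The preprint [ITC] treats $\ell$-adic statements about one-cycles on SRC varieties in arbitrary characteristic.

Tian suggested that his theorem should persist in positive and mixed characteristic [Tia, Remark 1.2]. His method uses regular models, the minimal model program and étale cohomology with invertible coefficients. In residue characteristic $p$, the first two are unavailable in general and the third does not see $p$-torsion.

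### New results

**Theorem A.** *Let $k$ be algebraically closed of characteristic $p>0$. Let $K$ be $k((t))$ or the function field of a curve over $k$. For every SRC variety $X$ over $K$, the map $\deg\colon CH_0(X)\to\mathbb Z$ is an isomorphism.*

Together with [IHC], this gives Tian's theorem over $k((t))$ for every algebraically closed field $k$.

In the next two theorems, $K$ is a complete discretely valued field of characteristic $0$ whose residue field is algebraically closed of characteristic $p>0$.

**Theorem B.** *For all $r,e$ there is an integer $p_0(r,e)$, independent of $K$, with the following property. If $p>p_0(r,e)$ and $X\subset\mathbb P^r_K$ is an SRC variety of degree at most $e$, then $\deg\colon CH_0(X)\to\mathbb Z$ is an isomorphism.*

There is no condition on the reduction of $X$ or the ramification of $K$. By boundedness [KMM], the conclusion holds for all smooth Fano varieties of dimension $d$ once $p$ exceeds a constant depending only on $d$.

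**Theorem C.** *For any $p$, if an SRC variety $X$ over $K$ has a projective strictly semistable model, then $A_0(X)$ is killed by a power of $p$.*

The statements over complete fields extend to the fraction field $K$ of an excellent henselian discrete valuation ring, such as $\mathbb Q_p^{\rm nr}$. Indeed, $\widehat K/K$ is separable, and a smooth $K$-variety with a $\widehat K$-point has a $K$-point. So both the existence of points and rational equivalences descend.

I have not seen the full text of [ITC], and I claim no priority for the prime-to-$p$ part of Theorem A. To my knowledge its $p$-primary part is new, as are Theorems B and C. None of the 2026 preprints is used below. The general mixed characteristic case for small $p$ is not settled here.

### Method

Sections 3 and 4 treat function fields. We smooth a union of sections to a multisection, then degenerate it to a union of sections permuted transitively by monodromy. Deforming covers of the base in this way goes back to Graber–Harris–Starr [GHS].

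Section 5 passes to $k((t))$ by a uniform lifting theorem for curves, which extends the idea of [Kol04] to bad reduction. Section 6 treats mixed characteristic. The transfer argument there is modelled on Denef's proof of the Ax–Kochen theorem [Den]. The analogue of Theorem B for rational points is due to Duesler–Knecht [DK].

## 2. Preliminaries

Throughout, $k$ is algebraically closed. In Sections 2 and 3 its characteristic is arbitrary. For $x,y\in X(L)$, write $x\sim y$ if they have the same class in $CH_0(X_L)$. We use the following known facts.

**(P1)** If $X$ is SRC over a field $F$, some $N\ge1$ kills $A_0(X_L)$ for all fields $L\supset F$ [CT, Proposition 11.1].

**(P2)** Let $X$ be projective over $F$. A discrete valuation on a field $L\supset F$, trivial on $F$ and with residue field $\kappa$, gives a specialization homomorphism $CH_0(X_L)\to CH_0(X_\kappa)$. It takes a cycle to the special fibre of its closure [Ful, §20.3].

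We also apply this to Gauss valuations over the algebraic closure of a Laurent series field. This is legitimate because any given relation is defined over a finite extension, where the valuation is discrete.

If $F=k(C)$ for a curve $C$ and $\Omega\supset k$ is a field, then $CH_0(X)\to CH_0(X_{\Omega(C)})$ is injective. Indeed, a relation is defined over $F(V)$ for a smooth $k$-variety $V$, and can be specialized to a $k$-point of $V$.

**(P3)** An SRC variety over the function field of a curve over $k$ has a rational point [GHS, dJS].

**(P4)** Let $Y$ be SRC of dimension at least $3$ over a perfect field, and let $S\subset Y$ be finite and smooth. There is a smooth geometrically irreducible variety parametrizing smooth rational curves in $Y$ that contain $S$ and on which $T_Y$ is ample [KS, Theorem 16].

Now let $B=\mathbb P^1_k$, let $F=k(B)=k(u)$, and let $X$ be SRC over $F$. A *smooth model* of $X$ is a smooth quasi-projective $B$-scheme $\mathcal U$ with generic fibre $X$. Almost all its fibres are SRC varieties [Kol96, IV.3.11]. Put $T=T_{\mathcal U/B}$.

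A section $s$ is *free* if $s^*T$ is globally generated. Two sections have the *same type* if they meet the same connected component of $\mathcal U_b$ for every $b\in B(k)$.

**(P5)** Let $\mathcal C\to H$ be a flat projective family of curves with a morphism $\mathcal C\to B$. A *lift* is a $B$-morphism $f\colon C_h\to\mathcal U$. The scheme of lifts is smooth over $H$ at $f$ if $H^1(C_h,f^*T)=0$. For lifts with prescribed value along a section $Z$ of the smooth locus of $\mathcal C\to H$, the condition is $H^1(C_h,f^*T(-Z))=0$ [Kol96, II.1.7]. Both groups vanish if $C_h$ is a nodal tree of rational curves and $f^*T$ is globally generated on each component.

**(P6)** Given a section $x$, there is a free section of the same type that is algebraically equivalent to $x$ plus vertical curves. This is the usual smoothing of a comb with very free teeth in good fibres [Kol96, II.7.9, II.7.10, proof of IV.6.10].

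The argument for part (a) of the next lemma is also used in [ASR, Lemma 27].

**Lemma 2.1.** *Let $C$ be a smooth projective curve over $k$, and let $X$ be SRC over $k(C)$.*

*(a) On any finite type $C$-scheme with generic fibre $X$, algebraically equivalent one-cycles have the same restriction to $CH_0(X)$.*

*(b) If $\kappa\supset k$ is algebraically closed, $s\in X(\kappa(C))$ and $\sigma\in\operatorname{Aut}(\kappa/k)$, then $\sigma s\sim s$.*

*Proof.* (a) Algebraically trivial classes are generated by images of Jacobians, so they form a divisible group. By (P1), $CH_0(X)$ has no nonzero divisible subgroup.

(b) The point $s$ is a $\kappa$-point of the $k$-scheme of sections of a projective model. The points $s$ and $\sigma s$ lie on the same irreducible component, and this component stays irreducible over $\kappa$. Apply (a) over $\kappa$. ∎

In particular, the free section in (P6) is equivalent to $x$.

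## 3. Sections of the same type

**Proposition 3.1.** *If $x,y$ are sections of the same type of a smooth model $\mathcal U\to B$, then $x\sim y$.*

Replacing $\mathcal U$ by $\mathcal U\times\mathbb P^3$, we assume $\dim X\ge3$. Let $\mathcal S$ be the scheme of free sections. By (P5), both $\mathcal S$ and the evaluation map $\mathcal S\times B\to\mathcal U$ are smooth. On each connected component of $\mathcal S$ the type is constant. So is the class in $CH_0(X)$, by Lemma 2.1.

**Lemma 3.2.** *For each section $x$ there is a component $\mathcal S_x$ of $\mathcal S$, with the type and class of $x$, such that $\mathcal S_x\times B\to\mathcal U$ has geometrically irreducible generic fibre.*

*Proof.* By (P6) we may assume that $x$ is free. Let $L$ be the perfect closure of $k(\mathcal U)$. Let $\eta\in\mathcal U(L)$ be the tautological point, and let $b\in B(L)$ be its image.

Apply (P4) to the points $x(b)$ and $\eta$ of $\mathcal U_b=X_L$. We obtain a regular extension $L_1/L$ and a very free curve $g\colon\mathbb P^1_{L_1}\to\mathcal U_b$ with $g(0)=x(b)$ and $g(\infty)=\eta$.

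Blow up $B\times\operatorname{Spec}L_1[[\epsilon]]$ at $(b,0)$. Let $Z$ be the strict transform of the constant section $b$. Parametrize the exceptional curve so that the node is $0$ and $Z$ meets it at $\infty$.

By (P5), the lift $x\cup g$ of the special fibre extends to a lift sending $Z$ to $\eta$. Its generic fibre is a section $s$ over $L_2=L_1((\epsilon))$ with $s(b)=\eta$. By semicontinuity $H^1(s^*T(-b))=0$, so $s$ is free.

Let $\mathcal S_x$ be the component containing $s$. The generic fibre of $\mathcal S_x\times B\to\mathcal U$ is smooth and connected, and it has the $L_2$-point $(s,b)$. Since $k(\mathcal U)$ is separably closed in $L_2$, this fibre is geometrically irreducible.

For $b_0\in B(k)$, the point $s(b_0)$ specializes to $x(b_0)$. So $\mathcal S_x$ has the type of $x$. If $s_0\in\mathcal S_x(k)$, then $s\sim s_0$ over $\overline{L_2}(u)$. Specializing at $\epsilon=0$ and using (P2) gives $x\sim s_0$. ∎

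*Proof of Proposition 3.1.*

**Step 1: pairs of sections that meet.** Put
$$P=(\mathcal S_x\times B)\times_{\mathcal U}(\mathcal S_y\times B)=\{(s,s',b): s(b)=s'(b)\}.$$
This scheme is smooth over $\mathcal U$ with geometrically irreducible generic fibre. Hence $P$ is irreducible and smooth over $B$, and $k(B)$ is algebraically closed in $k(P)$.

The map $P\to B$ is **surjective**. Indeed, the images of $\mathcal S_x$ and $\mathcal S_y$ in $\mathcal U_b$ are nonempty open subsets of the same irreducible component, so they meet.

**Step 2: lifts of conics.** Take affine coordinates $(u,w)$ on $\mathbb P^2$. Let $O$ be the common point at infinity of the lines $u=\text{const}$. Then $u$ is a morphism $\mathrm{Bl}_O\mathbb P^2\to B$.

The total transforms of plane conics form a flat family over $H=\mathbb P^5$. Let $M$ be the scheme of lifts $f$ of these curves with $H^1(f^*T)=0$. It is smooth over $H$.

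Let $D$ be the variety of ordered pairs $(\Lambda,\Lambda')$ of distinct lines with $O\notin\Lambda$. It dominates $B$ through $(\Lambda,\Lambda')\mapsto u(\Lambda\cap\Lambda')$. By Step 1, $D\times_BP$ is irreducible.

A point of $D\times_BP$ defines a lift of the conic $\Lambda+\Lambda'$: use $s\circ u$ on $\Lambda$, and $s'\circ u$ on the total transform of $\Lambda'$. By (P5), this gives a morphism $D\times_BP\to M$. Its image lies in one connected component $M_0$.

**Step 3: the generic fibre of $M_0\to H$ is geometrically irreducible.** Let $H'$ be the normalization of $H$ in the algebraic closure of $k(H)$ in $k(M_0)$. We have maps $M_0\to H'\to H$, and we must show that the finite map $H'\to H$ has degree one.

This map is étale along the image of $M_0$. To see this, take an étale local section $V\to M_0$ of $M_0\to H$ through a given closed point, with $V$ connected. It gives a section of $H'\times_HV\to V$. The source is normal of pure dimension $\dim V$, so the image of the section is a connected component.

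Fix a line $\Lambda$ not containing $O$, and a point $Q\notin\Lambda$. The conics $\Lambda+\Lambda'$ with $Q\in\Lambda'$ form a line $\Gamma\subset H$. It lifts to $D$ and maps isomorphically to $B$. So Step 2 gives a $\Gamma$-morphism
$$P=\Gamma\times_BP\longrightarrow H'\times_H\Gamma .$$
Let $\Gamma'$ be the reduced closure of its image. Since $k(\Gamma)$ is algebraically closed in $k(P)$, the finite map $\Gamma'\to\Gamma$ is birational, hence an isomorphism.

Since $P\to\Gamma$ is surjective, all of $\Gamma'$ lies in the image of $M_0$. Thus $H'\to H$ is étale along $\Gamma'$, and $\Gamma'$ is open and closed in $H'\times_H\Gamma$.

The preimage of a line in an irreducible finite cover of projective space is connected [FL, Theorem 2.1]. Hence $H'\times_H\Gamma=\Gamma'$, and the degree is one.

**Step 4: exchanging the two lines.** Let $\kappa$ be an algebraic closure of the rational function field $k(a,b,a',b')$. Let $h\in H(\kappa[[\lambda]])$ be the conic
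$$(w-au-b)(w-a'u-b')=\lambda ,$$
with special fibre $\Lambda+\Lambda'$. The generic point of $\operatorname{Spec}\kappa[[\lambda]]$ maps to the generic point of $H$, because $a,b,a',b',\lambda$ are algebraic over the field generated by the coefficients.

Choose $(s,s')\in P(\kappa)$ over $u(\Lambda\cap\Lambda')$. By smoothness, the corresponding lift of $\Lambda+\Lambda'$ extends to a point $f\in M_0(\kappa[[\lambda]])$ over $h$.

Let $\sigma\in\operatorname{Aut}(\kappa/k)$ exchange $(a,b)$ and $(a',b')$, and let it act on $\kappa[[\lambda]]$ coefficientwise. It fixes $h$, so $\sigma f$ also lies over $h$.

Let $\Omega=\overline{\kappa((\lambda))}$, and let $C$ be the smooth conic $h_\Omega$. By Step 3, $f$ and $\sigma f$ lie in one irreducible family of sections of $\mathcal U\times_BC\to C$. Lemma 2.1 gives $f\sim\sigma f$ over $\Omega(C)$.

Now specialize at the generic point of $\Lambda$. The valuation is trivial on $k(u)$ and has residue field $\kappa(u)$. The reductions of $f$ and $\sigma f$ are $s$ and $\sigma s'$. Therefore
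$$x\sim s\sim\sigma s'\sim y$$
over $\kappa(u)$. By (P2), $x\sim y$ over $k(u)$. ∎

## 4. Function fields

**Proposition 4.1.** *Let $\mathcal U\to B$ be a smooth model whose fibres over $\mathbb A^1$ are connected. Then any two sections $x,y$ satisfy $x\sim y$.*

*Proof.* Take $N\ge2$ as in (P1). By (P6) we may assume that $x$ and $y$ are free.

Choose $a_0\in k$ such that $\mathcal U_{a_0}$ is SRC. Apply (P4) to $\mathcal U_{a_0}\times\mathbb P^3$ and project. This gives a very free curve $g\colon\mathbb P^1\to\mathcal U_{a_0}$ and distinct $p_1,\dots,p_N\in k$ with
$$g(p_1)=x(a_0),\qquad g(p_i)=y(a_0)\quad(i\ge2).$$

**Step 1: a family of multisections.** Put $\psi(z)=\sum_{i=1}^N(z-p_i)^{-1}$. Let $\mathcal C\to\mathbb A^2_{a,\epsilon}$ be the blow-up of $\mathbb P^1_z\times\mathbb A^2$ along the loci $\{z=p_i,\ \epsilon=0\}$. The formula
$$u=a+\epsilon\psi(z)$$
defines a morphism $\mathcal C\to B$. The strict transform $Z_i$ of $\{z=p_i\}$ is a section over $\mathbb A^2$, and it maps to $\infty\in B$.

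The fibre over $(a_0,0)$ consists of a line contracted to $a_0$ and $N$ exceptional curves, each mapping isomorphically to $B$. Lift this fibre by $g,x,y,\dots,y$. By (P5), this lift belongs to an irreducible $k$-variety $M$ of lifts that is smooth over $\mathbb A^2$. Connectedness of $M$ and Lemma 2.1 give two facts.

(i) For each $i$, all members of $M$ send $Z_i$ into the same connected component of $\mathcal U_\infty$.

(ii) For algebraically closed $\Omega\supset k$, the one-cycle of any $f\in M(\Omega)$ restricts to $x+(N-1)y$ in $CH_0(X_{\Omega(u)})$.

**Step 2: a second degeneration.** Let $\theta$ be transcendental over $k$. Put $\kappa=\overline{k(\theta)}$ and $\Omega=\overline{\kappa((\lambda))}$. The point $(a,\epsilon)=(-\theta/\lambda,1/\lambda)$ is generic in $\mathbb A^2$, so some $f\in M(\Omega)$ lies over it. We regard $f$ as a point of $X(\Omega(z))$, where
$$u=(\psi(z)-\theta)/\lambda .$$

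The map $\psi$ is separable of degree $N$. So $\psi(z)=\theta$ has $N$ simple roots $q_1,\dots,q_N\in\kappa$, all conjugate over $k(\theta)$.

Let $v_j$ be the Gauss valuation of $\Omega(z)$ in the variable $\zeta_j=(z-q_j)/\lambda$. At $v_j$, the function $u$ reduces to $\psi'(q_j)\zeta_j$. Thus the $v_j$ are $N$ distinct extensions of the Gauss valuation of $\Omega(u)$, each with residue field $\kappa(u)$. That valuation is therefore totally split in $\Omega(z)$.

Let $s_j\in X(\kappa(u))$ be the reduction of $f$ at $v_j$. Specializing (ii) gives
$$s_1+\dots+s_N=x+(N-1)y\quad\text{in }CH_0(X_{\kappa(u)}).\tag{1}$$

**Step 3: all the $s_j$ are equivalent.** Choose $\sigma\in\operatorname{Aut}(\kappa/k(\theta))$ with $\sigma q_1=q_j$. Extend it coefficientwise to $\kappa((\lambda))$, and then to $\Omega$. It preserves the valuation. Letting $\sigma$ fix $z$, we see that it fixes $u$ and carries $v_1$ to $v_j$.

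Both $f$ and $\sigma f$ are sections of the smooth model $\mathcal U\times_B\mathbb P^1_\Omega\to\mathbb P^1_\Omega$. They have the same type: at the points $p_i$ this is (i), and all other fibres are connected. Proposition 3.1, applied over $\Omega$, gives $f\sim\sigma f$.

Specializing at $v_j$ gives $s_j\sim\sigma s_1$. Lemma 2.1(b) gives $\sigma s_1\sim s_1$. Now (1) reads
$$x-y=N(s_1-y)=0.$$
By (P2), $x\sim y$ over $k(u)$. ∎

*Proof of Theorem A for $K=k(C)$.* Let $x,y\in X(K)$. Choose a dense open subset $C^\circ$ of the smooth projective curve $C$ over which $X$ has a smooth projective model with connected fibres.

We use Abhyankar's trick to move all bad places to infinity. Take a separable finite map $t\colon C\to\mathbb P^1$. Take a nonconstant polynomial $\rho(t)$ vanishing at its finite branch points and at the finite points of $t(C\setminus C^\circ)$. Put
$$u=t+\rho(t)^{-p}.$$
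Since $du=dt$, the map $u\colon C\to B$ is étale over $\mathbb A^1$. Also $u^{-1}(\mathbb A^1)\subset C^\circ$.

The Weil restriction $Y=R_{K/k(u)}X$ is geometrically a product of conjugates of $X$, so it is SRC. It has a smooth projective model over $\mathbb A^1$ with connected fibres. By Néron smoothening [BLR, §3.1], we can extend this to a smooth model over $B$ in which $x,y\in X(K)=Y(k(u))$ are sections.

Proposition 4.1 gives $x\sim y$ on $Y$. Base change to $K$ and push-forward along the canonical map $Y_K\to X$ give $x\sim y$ on $X$.

Finally, fix $y\in X(K)$, which exists by (P3). A closed point of $X$ with residue field $K'$ is the push-forward of a rational point of $X_{K'}$. Since $K'$ is again the function field of a curve over $k$, that rational point is equivalent to $y$. So $y$ generates $CH_0(X)$. ∎

## 5. Laurent series fields

Let $\mathcal O=k[[t]]$ and $K=k((t))$, and let $X$ be SRC over $K$ of dimension $d\ge1$. It need not be defined over the function field of a curve. We will show that rational equivalences can be transported to $X$ from any sufficiently close variety. The required closeness does not depend on the rational equivalence.

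For an $\mathcal O$-scheme $Z$, put $Z_n=Z\otimes\mathcal O/t^n$. Call an $\mathcal O$-algebra *admissible* if it is noetherian, $t$-adically complete and $t$-torsion free.

### 5.1. Uniform families of rational curves

**Lemma 5.1.** *There are a flat projective model $\mathcal X\subset\mathbb P^r_{\mathcal O}$ of $X$ and finitely many affine open subsets covering $\mathcal X_1$, called charts, with the following property. Let $A$ be the $t$-adically completed ring of a chart, and let $\iota\in\mathcal X(A)$ be the tautological point. There are $\gamma_1,\dots,\gamma_d\in A[\zeta]^{r+1}$ such that:*

*(a) each $\gamma_i$ satisfies the homogeneous equations of $\mathcal X$, and $\gamma_i(0)$ is a unimodular vector representing $\iota$;*

*(b) the tangent vectors $\tau_i\in\operatorname{Hom}_A(\iota^*\Omega^1_{\mathcal X/\mathcal O},A)$ of the $\gamma_i$ at $\zeta=0$ form a basis after inverting $t$.*

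*Proof.* Let $V$ be the $K$-scheme of very free maps $g\colon\mathbb P^1\to X$. The map $g\mapsto(g(0),g'(0))$ from $V$ to the tangent bundle is smooth, because $H^1(g^*T_X(-2))=0$.

Let $\xi$ be a point of the Berkovich space $X^{\rm an}$. Its local ring is henselian, and the residue field $\kappa(\xi)$ is a henselian valued field [Ber, 2.1.5, 2.3.3]. In particular $\kappa(\xi)$ is large: on a smooth connected variety with a rational point, rational points are Zariski dense.

Over a large field, every rational point of an SRC variety is $g(0)$ for some very free $g$ defined over that field ([Kol99, Theorem 1.4]; see [CT, §10]). Apply this to the tautological point of $X(\kappa(\xi))$. By largeness and the smoothness noted above, there are $d$ such curves with independent tangent vectors.

By Hensel's lemma these curves extend over the local ring, hence over an affinoid neighbourhood of $\xi$. After shrinking it, the tangent vectors remain a basis there.

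Finitely many such neighbourhoods cover the compact space $X^{\rm an}$. After an admissible blow-up of a flat projective model, they are the generic fibres of a formal open cover [BL, Lemma 4.4]. Refine this cover to charts on which $\mathcal O(1)$ is trivial.

Each curve is now given by a vector in $A[1/t][\zeta]^{r+1}$ whose constant term is a unimodular vector over $A$ representing $\iota$. Replacing $\zeta$ by $t^a\zeta$ for large $a$ makes all coefficients integral. ∎

Part (b) of the next lemma is a form of Elkik's lemma [Elk].

**Lemma 5.2.** *There is an integer $c\ge1$ with the following properties.*

*(a) For each chart $A$, each $A$-algebra $R$ and each $\delta\in\operatorname{Hom}_A(\iota^*\Omega^1_{\mathcal X/\mathcal O},R)$, we have $t^c\delta\in\sum_iR\tau_i$.*

*(b) If $R$ is admissible and $n\ge2c+1$, every $h\in\mathcal X(R/t^n)$ is congruent modulo $t^{n-c}$ to a point of $\mathcal X(R)$.*

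*Proof.* (a) The map $\tau=(\tau_i)\colon\iota^*\Omega^1\to A^d$ becomes an isomorphism after inverting $t$. So for large $c$ there is a linear map $\omega$ with $\omega\tau=t^c$. Then $t^c\delta=(\delta\omega)\tau$.

(b) Embed an affine open subset of $\mathcal X$ in affine space. Its conormal map is split injective after inverting $t$. So a power of $t$ kills the functor $\operatorname{Ext}^1(L_{\mathcal X/\mathcal O},-)$ on this open subset. Using a finite cover, choose $c$ so that $t^c$ kills $\operatorname{Ext}^1(Lh^*L_{\mathcal X/\mathcal O},-)$ on quasi-coherent sheaves, for every map $h$ from an affine scheme to $\mathcal X$.

The obstruction to lifting $h$ to $R/t^{n+c+1}$ has coefficients in $t^nR/t^{n+c+1}R$. By functoriality, its image under
$$t^nR/t^{n+c+1}R\longrightarrow t^{n-c}R/t^{n+1}R$$
is the obstruction to lifting $h\bmod t^{n-c}$ to $R/t^{n+1}$. Both ideals have square zero. Both are isomorphic to $R/t^{c+1}$, and under these identifications the map is multiplication by $t^c$.

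So the second obstruction vanishes. We obtain $h'\in\mathcal X(R/t^{n+1})$ with $h'\equiv h \pmod{t^{n-c}}$. Iterate and pass to the limit. ∎

Put $j=2c+1$. For $R$ admissible and $f\in\mathcal X(R)$, put
$$T(f)=\operatorname{Hom}(f^*\Omega^1_{\mathcal X/\mathcal O},R/t^j).$$
This module depends only on $f\bmod t^j$. For $n\ge j$, the points of $\mathcal X(R/t^{n+j})$ congruent to $f$ modulo $t^n$ are exactly the points $f+t^n\delta$ with $\delta\in T(f)$. By Lemma 5.2(b), for each $\delta$ there is $f'\in\mathcal X(R)$ with
$$f'\equiv f+t^n\delta\pmod{t^{n+c+1}}.\tag{2}$$

Suppose that $w\in\mathcal X(R)$ reduces into a chart, so that it comes from a homomorphism $A\to R$. For $\zeta\in t^jR$, evaluating $\gamma_i$ gives a point $\gamma_i(w,\zeta)\in\mathcal X(R)$ congruent to $w$ modulo $t^j$. If $n\ge j$, $\beta\in R$ and $w'\equiv w+t^n\delta \pmod{t^{n+c+1}}$, Taylor's formula gives
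$$\gamma_i(w',\zeta+t^n\beta)\equiv\gamma_i(w,\zeta)+t^n(\delta+\beta\tau_i)\pmod{t^{n+c+1}}.\tag{3}$$

**Lemma 5.3.** *Let $K'/K$ be finite. If $w,w'\in\mathcal X(\mathcal O_{K'})$ are congruent modulo $t^{3c+1}$, then $w\sim w'$ over $K'$.*

*Proof.* Choose a chart containing the reduction of $w$. For $\zeta\in(t^j\mathcal O_{K'})^d$ put
$$E(\zeta)=\gamma_d(\dots\gamma_2(\gamma_1(w,\zeta_1),\zeta_2)\dots,\zeta_d).$$
This point is joined to $w$ by a chain of rational curves over $K'$.

Suppose that $w'\equiv E(\zeta)\pmod{t^n}$ with $n\ge3c+1$. This holds initially with $\zeta=0$. Write $w'\equiv E(\zeta)+t^n\delta$, and write $t^c\delta=\sum\beta_i\tau_i$ by Lemma 5.2(a). By (3),
$$E(\zeta+t^{n-c}\beta)\equiv w'\pmod{t^{n+1}}.$$
Iterating gives $\zeta$ with $E(\zeta)=w'$. ∎

### 5.2. Lifting curves

**Proposition 5.4.** *Let $\mathcal C$ be a flat projective $\mathcal O$-scheme of relative dimension one. Let $h\colon\mathcal C_{5c+1}\to\mathcal X$ be an $\mathcal O$-morphism, and let $\Sigma\subset\mathcal C_1$ be a finite set of closed points. Then there are an open subset $\mathcal V\subset\mathcal C$, containing $\Sigma$ and all but finitely many points of $\mathcal C_1$, and an $\mathcal O$-morphism $f\colon\mathcal V\to\mathcal X$ with $f\equiv h\pmod{t^{3c+1}}$.*

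*Proof.* Choose a finite morphism $z\colon\mathcal C\to\mathbb P^1_{\mathcal O}$. For a closed point $P\in\mathcal C_1$ with $z(P)\in k$, put $z_P=z-z(P)$ and $R_P=\widehat{\mathcal O}_{\mathcal C,P}$. Let $R_P^\circ$ be the $t$-adic completion of $R_P[1/z_P]$. Fix a chart containing $h(P)$ for each such $P$.

**Step 1: the linear problem.** Let $\mathcal T=\mathcal Hom(h^*\Omega^1_{\mathcal X/\mathcal O},\mathcal O_{\mathcal C_j})$. The space $G=H^1(\mathcal C_j,\mathcal T)$ has finite dimension over $k$.

For a nonempty finite set $J\subset k$, the open set $U=\mathcal C_1\setminus z^{-1}(J)$ is affine. Local cohomology gives an exact sequence
$$\mathcal T(U)\oplus\bigoplus_{z(P)\in J}\mathcal T(R_P)\longrightarrow\bigoplus_{z(P)\in J}\mathcal T(R_P^\circ)\longrightarrow G\longrightarrow0 .$$

For $a\in k$, let $G(a)\subset G$ be the image of $\bigoplus_{z(P)=a}z_P^{-1}\mathcal T(R_P)$. Let $G_i(a)$ be the image of $\bigoplus_{z(P)=a}z_P^{-1}R_P\tau_i$. Lemma 5.2(a) gives $t^cG(a)\subset\sum_iG_i(a)$. By Serre vanishing for $\mathcal T\otimes z^*\mathcal O(n)$, the spaces $G(a)$ span $G$ when $a$ ranges over any infinite set.

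Choose a cofinite set $Q\subset k\setminus z(\Sigma)$ for which each of the spaces $\sum_{a\in Q}G_i(a)$ has minimal dimension. Removing finitely many elements of $Q$ does not change these spaces. Hence there are **disjoint** nonempty finite sets $J_1,\dots,J_d\subset Q$ with
$$t^cG\subset\sum_i\sum_{a\in J_i}G_i(a).$$

Take $J=\bigcup J_i$. When $z(P)\in J_i$, write $\gamma_P=\gamma_i$ and $\tau_P=\tau_i$. By the exact sequence, for every family $\delta_P\in\mathcal T(R_P^\circ)$ there are $v\in\mathcal T(U)$, $v_P\in\mathcal T(R_P)$ and $\beta_P\in R_P$ with
$$t^c\delta_P=v_P+\frac{\beta_P}{z_P}\tau_P-v\qquad\text{for all }P\text{ over }J.\tag{4}$$

**Step 2: iteration.** Let $R_U$ be the ring of functions on $U$ of the formal completion of $\mathcal C$. The rings $R_U$, $R_P$ and $R_P^\circ$ are admissible. We will find $f\in\mathcal X(R_U)$, $w_P\in\mathcal X(R_P)$ and $b_P\in t^jR_P$ such that
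$$f=\gamma_P(w_P,b_P/z_P)\quad\text{in }\mathcal X(R_P^\circ).\tag{5}$$

By Lemma 5.2(b), start with $f$ and $w_P$ congruent to $h$ modulo $t^{4c+1}$, and with $b_P=0$.

Suppose that (5) holds modulo $t^n$, where $n\ge4c+1$. Write $f\equiv\gamma_P(w_P,b_P/z_P)+t^n\delta_P$ and solve (4). Using (2), replace $f$ and $w_P$ by points congruent modulo $t^{n+1}$ to $f+t^{n-c}v$ and $w_P+t^{n-c}v_P$. Replace $b_P$ by $b_P+t^{n-c}\beta_P$. By (3) and (4), equation (5) now holds modulo $t^{n+1}$.

All these changes vanish modulo $t^{3c+1}$, so the linear problem stays the same. The process converges to a solution of (5) with $f\equiv h\pmod{t^{3c+1}}$.

**Step 3: algebraization.** The point $f$ is given by an invertible $R_U$-module with $r+1$ generating sections. Over $R_P$, take the trivial module with the vector
$$z_P^{\,e}\,\gamma_P(w_P,b_P/z_P)\in R_P^{r+1},$$
where $e$ bounds the degrees of the $\gamma_i$ in $\zeta$.

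By (5), these data are uniquely isomorphic over $R_P^\circ$. Apply formal gluing on each $\mathcal C_n$, followed by Grothendieck's existence theorem. We obtain a line bundle on $\mathcal C$ with $r+1$ sections that satisfy the equations of $\mathcal X$ and generate along $U$. They define the required morphism on an open set $\mathcal V$ with $\mathcal V_1=U$. ∎

**Corollary 5.5.** *Let $\mathcal X'$ be flat and projective over $\mathcal O$, with generic fibre $X'$ and an $\mathcal O$-isomorphism $\mathcal X'_{5c+1}\cong\mathcal X_{5c+1}$. There is a homomorphism $\Theta\colon CH_0(X')\to CH_0(X)$ such that $\Theta(x')=x$ whenever $x'\in\mathcal X'(\mathcal O)$ and $x\in\mathcal X(\mathcal O)$ are congruent modulo $t^{3c+1}$.*

*Proof.* A closed point of $X'$ with residue field $K'$ extends to a point $w'\in\mathcal X'(\mathcal O_{K'})$. By Lemma 5.2(b), choose $w\in\mathcal X(\mathcal O_{K'})$ congruent to $w'$ modulo $t^{3c+1}$. Define $\Theta$ on cycles by
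$$\Theta\big(w'_*[\operatorname{Spec}K']\big)=w_*[\operatorname{Spec}K'].\tag{6}$$
By Lemma 5.3, this class is independent of $w$. The same lemma shows that (6) holds for every finite extension $K'/K$ and every pair $w',w$ congruent modulo $t^{3c+1}$.

Let $C$ be a regular integral projective $K$-curve, with a map $f'\colon C\to X'$ and a function $\varphi\in K(C)^*$. Choose a flat projective model $\mathcal C$ over which $f'$ extends. Let $\Sigma$ consist of the specializations of the zeros and poles of $\varphi$.

Apply Proposition 5.4 to $h=f'\bmod t^{5c+1}$. The resulting map extends to a morphism $f\colon C\to X$. By (6),
$$\Theta(f'_*\operatorname{div}\varphi)=f_*\operatorname{div}\varphi=0 .$$
So $\Theta$ respects rational equivalence. ∎

*Proof of Theorem A for $K=k((t))$.* Let $x,y\in X(K)$. The triple $(\mathcal X,x,y)$ is an $\mathcal O$-point of a finite type $k$-scheme, namely the fibre square of the universal family over a Hilbert scheme of $\mathbb P^r$.

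By Greenberg's theorem [Gre], it can be approximated to any order by a triple $(\mathcal X',x',y')$ over the henselization of $k[t]_{(t)}$. Being SRC is an open condition, so the generic fibre of a close approximation is SRC. This fibre and its two points are defined over a finite extension of $k(t)$ inside $K$. Section 4 gives $x'\sim y'$, and Corollary 5.5 gives $x\sim y$.

Approximating $\mathcal X$ alone, and using (P3) and Lemma 5.2(b), shows that $X(K)\ne\emptyset$. Every finite extension of $K$ is again a Laurent series field over $k$. As at the end of Section 4, one rational point therefore generates $CH_0(X)$. ∎

## 6. Mixed characteristic

We use the theorem of Saito–Sato [SS] in the following form; see [EW, §2]. Let $\mathcal X$ be regular, flat and projective over a complete discrete valuation ring with residue field $k$. Suppose that its generic fibre $X$ is smooth and its reduced special fibre is a simple normal crossing divisor $\sum_{i\in I}E_i$.

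For $n$ invertible in $k$, intersection with the $E_i$ gives an isomorphism $CH_1(\mathcal X)/n\cong(\mathbb Z/n)^I$. By localization,
$$CH_0(X)/n\;\cong\;(\mathbb Z/n)^I\Big/\Big\langle\big(\deg\mathcal O(E_i)|_\Gamma\big)_{i\in I}:\ \Gamma\subset\mathcal X_k\text{ a curve}\Big\rangle.\tag{7}$$
A closed point of $X$ corresponds to the vector of intersection numbers of its closure with the $E_i$.

### Proof of Theorem B

**Step 1: preparing the family.** The varieties in question are parametrized by a finite type $\mathbb Q$-scheme. By noetherian induction, it suffices to treat a smooth projective family $Y\to S$ of SRC varieties over an integral $\mathbb Q$-scheme of finite type. We are free to shrink $S$.

By (P1), the generic fibre has a decomposition of a multiple of its diagonal. Spreading this out, we may assume that one integer $N$ kills $A_0(Y_s)$ for all field-valued points $s$ of $S$.

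Weak toroidalization [ADK, Theorem 1.1] gives a birational model $(\bar Y,E)\to(\bar S,D)$ of $Y\to S$. Here $\bar Y$ and $\bar S$ are smooth and projective, $E$ and $D$ have simple normal crossings, and the morphism is log smooth. The group $CH_0$ is a birational invariant of smooth projective varieties. So after shrinking we may assume that $S\subset\bar S\setminus D$ and $Y=\bar Y|_S$.

Spread all of this out over $\mathbb Z[1/n]$, where $N\mid n$. Enlarging $n$, we may assume that $S$ is dense in every fibre of $\bar S$, and that all fibres of $Y\to S$ are SRC. We prove the assertion for $X=Y_s$ with $s\in S(K)$, whenever $p\nmid n$.

**Step 2: a base containing both characteristics.** Let $k$ be the residue field of $K$, and put $R=W(k)[[t]]$. Write $\mathcal O_K=R/(q)$, where $q(t)$ is an Eisenstein polynomial and $t$ maps to a uniformizer.

The point $s$ extends to $\bar S(\mathcal O_K)$. Near its specialization, choose étale coordinates $\xi_1,\dots,\xi_m$ with $D=\{\xi_1\cdots\xi_l=0\}$. Lift the values $\xi_i(s)$ to $R$, choosing the lift for $i\le l$ in the form $t^{a_i}\cdot(\text{unit})$. This defines a point $\tilde s\in\bar S(R)$ lifting $s$.

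For large $a$, we may change these lifts by arbitrary multiples of $t^aq$. Since $q\equiv t^{\deg q}\pmod p$, the resulting points $\tilde s\bmod p$ fill a nonempty $t$-adically open subset of $\bar S(k[[t]])$. So we can arrange that the generic point $s'$ of $\tilde s\bmod p$ lies in $S$.

Give $\operatorname{Spec}R$ the log structure defined by $t$. Then $\tilde s$ is a morphism of log schemes. The pull-back of $(\bar Y,E)$ in fine saturated Zariski log schemes is projective and log smooth over $R$. It is therefore log regular [Kat, Theorem 8.2].

By [Niz, §5], some log blow-up $\mathcal Z$ of this pull-back is regular. Equivalently, its characteristic monoids are free. It is still projective and log smooth over $R$. Put
$$\mathcal X=\mathcal Z\otimes_RR/(q),\qquad\mathcal X'=\mathcal Z\otimes_RR/(p).$$

These schemes are log smooth over $\mathcal O_K$ and $k[[t]]$ respectively, with free characteristic monoids. Hence they are regular and flat, and their reduced special fibres have simple normal crossings. Their generic fibres are smooth and birational to $Y_s$ and $Y_{s'}$. In particular, the generic fibre $X'$ of $\mathcal X'$ is SRC.

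**Step 3: comparison.** The two models have the same special fibre $\mathcal Z\otimes_Rk$. Let $Z_i$ be the irreducible components of $\{t=0\}\subset\mathcal Z$.

Local equations of the $Z_i$ form part of a basis of the characteristic monoid. So they restrict to part of a regular system of parameters on both $\mathcal X$ and $\mathcal X'$. Thus
$$Z_i\cap\mathcal X=Z_i\otimes_{W(k)}k=Z_i\cap\mathcal X'$$
is a regular divisor in each model. It is connected because $Z_i$ is connected and proper over $W(k)$.

The two special fibres therefore have the same components and multiplicities. The line bundles in (7) also agree on the special fibre, since both come from $\mathcal O(Z_i)$. By (7) and Theorem A,
$$CH_0(X)/N\cong CH_0(X')/N\cong\mathbb Z/N .$$

Since $X'$ has a rational point, some component has multiplicity one. By Hensel's lemma, $X(K)\ne\emptyset$. Hence $CH_0(X)=\mathbb Z\oplus A_0(X)$, and $A_0(X)=A_0(X)/N=0$. ∎

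### Proof of Theorem C

Let $\mathcal X$ be the given model, with reduced special fibre $\sum_{i\in I}E_i$. Let $\pi$ be a uniformizer, and assume $d=\dim X\ge1$. By Hensel's lemma there is a point $y\in X(K)$.

Choose $d-1$ general hyperplanes in the special fibre and lift them. They cut out a strictly semistable relative curve $\mathcal C\subset\mathcal X$, with smooth geometrically connected generic fibre $C$. Whenever $E_a\cap E_b\ne\emptyset$ for $a\neq b$, this curve has a node on $E_a\cap E_b$. Its completed local ring there is
$$\mathcal O_K[[v,w]]/(vw-\pi),$$
where $v$ and $w$ are local equations of $E_a$ and $E_b$.

Let $\eta\in X(K(C))$ be the generic point of $C$. We claim that $\eta\sim y$ over $\bar K(C)$.

Choose a finite map $C_{\bar K}\to\mathbb P^1_{\bar K}$, and take the Weil restriction of the constant family $X_{\bar K}\times C_{\bar K}\to C_{\bar K}$. This is a smooth model of an SRC variety. Its fibres are products of jet schemes of $X_{\bar K}$, so they are connected. By Proposition 3.1, the sections defined by $\eta$ and $y$ are equivalent. Base change and projection to $X$ prove the claim.

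The equivalence holds over $K'(C)$ for some finite extension $K'/K$. We may assume that its degree $e$ is at least $3$. By specialization, all points of $C(K')$ are equivalent on $X_{K'}$.

The extension $K'/K$ is totally ramified; let $\pi'$ be a uniformizer. At the node above, take the two $K'$-points
$$(v,w)=(\pi',\pi/\pi'),\qquad(v,w)=(\pi'^2,\pi/\pi'^2).$$
Their push-forwards have intersection numbers $(1,e-1)$ and $(2,e-2)$ with $(E_a,E_b)$, and zero with all other components. These push-forwards are equal in $CH_0(X)$.

Let $\ell\ne p$ be a prime. It follows that the basis vectors indexed by $a$ and $b$ have the same image in the group (7) for $n=\ell$. The special fibre is connected, so $CH_0(X)/\ell$ is cyclic.

Since $CH_0(X)=\mathbb Z\oplus A_0(X)$, we get $A_0(X)/\ell=0$ for every $\ell\ne p$. By (P1), a power of $p$ kills $A_0(X)$. ∎

## References

[ADK] D. Abramovich, J. Denef, K. Karu, *Weak toroidalization over non-closed fields*, Manuscripta Math. 142 (2013).

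[ASR] *Approximation of sections over real curves*, arXiv:2611.41331.

[Ber] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).

[BL] S. Bosch, W. Lütkebohmert, *Formal and rigid geometry I*, Math. Ann. 295 (1993).

[BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron Models*, Springer, 1990.

[CT83] J.-L. Colliot-Thélène, *Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces*, Invent. Math. 71 (1983).

[CT] J.-L. Colliot-Thélène, *Variétés presque rationnelles, leurs points rationnels et leurs dégénérescences*, Lecture Notes in Math. 2009 (numbering of the preprint version).

[Den] J. Denef, *Geometric proofs of theorems of Ax–Kochen and Eršov*, Amer. J. Math. 138 (2016).

[dJS] A. J. de Jong, J. Starr, *Every rationally connected variety over the function field of a curve has a rational point*, Amer. J. Math. 125 (2003).

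[DK] B. Duesler, A. Knecht, *Rationally connected varieties over the maximally unramified extension of $p$-adic fields*, Rocky Mountain J. Math. 47 (2017).

[Elk] R. Elkik, *Solutions d'équations à coefficients dans un anneau hensélien*, Ann. Sci. ENS 6 (1973).

[EW] H. Esnault, O. Wittenberg, *On the cycle class map for zero-cycles over local fields*, Ann. Sci. ENS 49 (2016).

[FL] W. Fulton, R. Lazarsfeld, *Connectivity and its applications in algebraic geometry*, Lecture Notes in Math. 862 (1981).

[Ful] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[GHS] T. Graber, J. Harris, J. Starr, *Families of rationally connected varieties*, J. Amer. Math. Soc. 16 (2003).

[Gre] M. Greenberg, *Rational points in Henselian discrete valuation rings*, Publ. Math. IHÉS 31 (1966).

[IHC] *The integral Hodge conjecture for one-cycles on rationally connected varieties*, arXiv:2612.11775.

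[ITC] *Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties*, arXiv:2612.03876.

[Kat] K. Kato, *Toric singularities*, Amer. J. Math. 116 (1994).

[KMM] J. Kollár, Y. Miyaoka, S. Mori, *Rational connectedness and boundedness of Fano manifolds*, J. Differential Geom. 36 (1992).

[Kol96] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.

[Kol99] J. Kollár, *Rationally connected varieties over local fields*, Ann. of Math. 150 (1999).

[Kol04] J. Kollár, *Specialization of zero cycles*, Publ. RIMS 40 (2004).

[KS] J. Kollár, E. Szabó, *Rationally connected varieties over finite fields*, Duke Math. J. 120 (2003).

[Lan] J. Lange, *On zero-cycles of varieties over Laurent fields*, arXiv:2402.14406.

[Niz] W. Nizioł, *Toric singularities: log-blow-ups and global resolutions*, J. Algebraic Geom. 15 (2006).

[SS] S. Saito, K. Sato, *A finiteness theorem for zero-cycles over $p$-adic fields*, Ann. of Math. 172 (2010).

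[Tia] Z. Tian, *Zero cycles on rationally connected varieties over Laurent fields*, arXiv:2010.04996.

[Wu] Wu, *One-cycles on rationally connected varieties*, arXiv:2612.01264.
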